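# Power-saving counting and exponential mixing on higher genus surfaces with arbitrary smooth metrics

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every smooth Riemannian metric on a closed orientable surface of genus at least two, we prove the prime geodesic theorem for free homotopy classes, and asymptotics for orbit and volume growth, all with power-saving error terms. We also construct an exponentially mixing measure of maximal entropy on the set of minimal geodesics. In particular, if the surface has no conjugate points, the unique measure of maximal entropy of its geodesic flow mixes exponentially.

## 1. Results

Throughout, $M$ is a closed connected orientable $C^\infty$ Riemannian surface of genus at least two. **We assume nothing about curvature, and conjugate points are allowed.** Let $\tilde M$ be the universal cover, $\Gamma$ the deck group, $\phi_t$ the geodesic flow on $SM$, and
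$$h=\lim_{T\to\infty}T^{-1}\log\operatorname{vol}B(x,T)>0$$
the volume entropy of $\tilde M$. Let $\pi(T)$ count the primitive free homotopy classes of oriented loops that contain a loop of length at most $T$. Let $\mathcal M\subset SM$ be the set of vectors whose geodesics lift to globally minimizing lines.

**Theorem A.** There is $\varepsilon>0$ such that
$$\pi(T)=\operatorname{Li}(e^{hT})+O(e^{(h-\varepsilon)T}).$$
Moreover, uniformly in $x,y\in\tilde M$,
$$\#\{\gamma\in\Gamma:d(x,\gamma y)\le T\}=c(x,y)e^{hT}+O(e^{(h-\varepsilon)T}),$$
$$\operatorname{vol}B(x,T)=c(x)e^{hT}+O(e^{(h-\varepsilon)T}),$$
where $c(x,y)$ and $c(x)$ lie between positive constants.

**Theorem B.** There is an invariant probability measure $\mathfrak m$ on $\mathcal M$, of entropy $h$, with the following property. For each $\beta\in(0,1]$ there are $C,c>0$ such that, for all $\beta$-Hölder $F,G$ on $SM$ and all $T\ge0$,
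$$\Big|\int F\cdot G\circ\phi_T\,d\mathfrak m-\int F\,d\mathfrak m\int G\,d\mathfrak m\Big|\le Ce^{-cT}\|F\|_\beta\|G\|_\beta .$$
If $M$ has no conjugate points, then $\mathcal M=SM$ and $\mathfrak m$ is the unique measure of maximal entropy.

### Previous results

* **Uniform hyperbolicity.** In negative curvature the leading asymptotics are due to Margulis [Ma]. For negatively curved surfaces, exponential mixing is due to Dolgopyat [Do] and the power saving to Pollicott and Sharp [PS2]. Tsujii and Zhang [TZ] proved exponential mixing for smooth mixing Anosov flows in dimension three.
* **Nonpositive curvature.** Knieper [Kn] proved uniqueness of the measure of maximal entropy, Babillot [Ba] its mixing, and Ricks [Ri] the leading asymptotics of $\pi(T)$.
* **No conjugate points.** Climenhaga, Knieper and War proved uniqueness and mixing [CKW1], and $\pi(T)\sim e^{hT}/hT$ [CKW2]. For continuous Green bundles, Gelfert and Ruggiero [GR] obtained uniqueness from an expansive model of the flow. Volume asymptotics are in Wu [Wu].
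* **Arbitrary metrics.** There are two-sided bounds for volume [Co] and for conjugacy classes [CK], and the entropy of $\mathcal M$ is known to be $h$ [GKOS].

The results in the last three items give no rate. To my knowledge, the rates in Theorems A and B are new even in nonpositive curvature, and for arbitrary metrics the leading terms in Theorem A are also new. The exponents are not explicit, and we make no claim about the Liouville measure.

### Method

As in [GR], we model the flow while preserving time. Our model is a suspension over a finite-type shift. Its roof need not be Hölder, but planarity makes it Hölder on average (§3).

The main task is to find cancellation at high frequency without stable and unstable foliations. Typical minimizing segments expand, and their directions branch at most scales (§4). Near such a segment the cross-ratio of distances is bilinear up to an exponentially small error (§6). An estimate of fractal uncertainty type (§5) then gives the cancellation.

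Section 4 adapts Yomdin's reparametrization [Yo], in the style of [BCS, Bu]. Section 5 is inspired by [DJ] and by Khalil's use of flattening [Kh]. Section 7 uses oscillation norms in the spirit of [Ke], and Lalley's renewal method [La].

## 2. Preliminaries

Constants $C,c>0$ may change from line to line. A *segment* is a unit-speed minimizing geodesic in $\tilde M$. We use the following known facts.

1. **Morse lemma [Mo].** Segments and quasi-geodesics stay uniformly close to the geodesic with the same endpoints for a background hyperbolic metric.
2. **[Co].** $\operatorname{vol}B(x,T)\asymp e^{hT}$ for $T\ge1$.
3. **[GKOS].** The topological entropy of $\phi_t|_{\mathcal M}$ is $h$.
4. **[Mo, FHS].** The shortest loop in the class of $\gamma\ne1$ has length $\lim_k d(x,\gamma^kx)/k$.
5. **Coding ([Se, AF]; see also [PS1, CP]).** There is a finite, strongly connected, aperiodic directed graph whose edges are labelled by standard generators of $\Gamma$ and their inverses. Call its paths *words*, and let $\gamma_w$ be the product of the labels of $w$. Then:
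   * Words are geodesic in the word metric, and $w\mapsto\gamma_w$ is boundedly finite-to-one.
   * Up to finitely many elements, $\Gamma$ is a finite disjoint union of injectively parametrized families $\{\gamma'\gamma_w\gamma''\}$. In each family $\gamma',\gamma''$ are fixed and $w$ runs through the words with given initial and terminal vertices.
   * With finitely many exceptions, prime cycles correspond bijectively to primitive conjugacy classes.

Fix $o\in\tilde M$. Put $\ell(w)=d(o,\gamma_wo)$, and call $p(w)=e^{-h\ell(w)}$ the *weight* of $w$. The Morse lemma gives
$$\ell(w)\asymp|w|,\qquad \ell(uv)=\ell(u)+\ell(v)+O(1).$$
By aperiodicity, $\sum_{|w|=n}p(w)$ is multiplicative in $n$ up to constants. Since $h$ is the critical exponent of $\sum_we^{-s\ell(w)}$, it follows that
$$\sum_{|w|=n}p(w)\asymp1.\tag{2.1}$$
This remains true if the initial or the terminal vertex is prescribed.

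Fix a large ball $Q$ around $o$. There is $D$ such that every segment from $Q$ to $\gamma_WQ$ passes within $D$ of $\gamma_wo$ for each prefix $w$ of $W$, and each of its points is within $D$ of such a point. Choose a segment $c_W$ from $o$ to $\gamma_Wo$ for each word $W$. For every $n$, $t$ and unit ball $U$,
$$\sum_{|W|=n,\ c_W(t)\in U}p(W)\le Ce^{-ht},\tag{2.2}$$
because these words begin with one of boundedly many prefixes $w$, each with $\ell(w)=t+O(1)$.

All estimates on words also apply to *reversed* words, obtained by reversing edges and inverting labels.

The *radial field* of a geodesic is the solution of $j''+Kj=0$ with $j(0)=0$, $j'(0)=1$, where $K$ is the curvature along it. Fix a large $\Lambda$. On a segment of length $T\ge2$, Riccati comparison gives
$$j(t)\asymp t\ \text{ on }(0,1],\qquad |j'/j|\le\Lambda\ \text{ on }[1,T-1].\tag{2.3}$$

## 3. Most bundles of segments are thin

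Let $\operatorname{wd}_t(x,z)$ be the supremum of $d(\dot c(t),\dot c'(t))$, measured in $S\tilde M$, over segments $c,c'$ that start at $x$ and pass within $D$ of $z$.

**Lemma 3.1.** For $0<\delta\le1$ and $0\le t\le T-C$,
$$\#\{z\in\Gamma o:\ T\le d(x,z)<T+1,\ \operatorname{wd}_t(x,z)>\delta\}\le C\delta^{-2}e^{ht}.$$

*Proof.* For each such $z$ choose $c,c'$ witnessing the width, and stop them at time $T-D-1$. They meet only at $x$. Join their endpoints by a segment, and take a subarc from $c$ to $c'$ whose interior misses both. Together with initial pieces of $c$ and $c'$, this arc bounds a Jordan domain $\Omega_z$. The arc lies within $C$ of $z$. The whole domain lies in a bounded neighbourhood of the hyperbolic segment $[x,z]$, since hyperbolic neighbourhoods of that segment are convex.

Suppose $z,z'$ are two such points, far apart. They lie in the same annulus about $x$, so the closing arc of each domain misses the closure of the other. Their sides meet only at $x$. Hence the boundary of each domain misses the other domain, and the domains are disjoint. The $\Omega_z$ therefore have bounded overlap.

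At some $t'\in[t+1,t+2]$ we have $d(c(t'),c'(t'))\ge\delta/C$. Both segments minimize from $x$, so $d(c(t'),c'(s))\ge|s-t'|$. By the triangle inequality, $c(t')$ is at distance at least $\delta/2C$ from all of $c'$. Thus $\Omega_z$ contains a half-disc of radius $\asymp\delta$ inside $B(x,t+3)$. Compare areas. ∎

Given $n$ and $\eta>0$, call a word *thin* if each of its prefixes $w$ satisfies
$$\operatorname{wd}_t(o,\gamma_wo)\le e^{\eta n-h(\ell(w)-t)/2}\qquad\text{for }0\le t\le\ell(w)-2\eta n/h.\tag{3.1}$$
Apply Lemma 3.1 at integer $t,T$ and sum over prefix lengths. For large $n$, the words of length $2n$ that are not thin have total weight at most $Cn^3e^{-2\eta n}$.

Next put
$$\omega(w)=\sup\big|d(x,z)-d(o,z)-d(x,z')+d(o,z')\big|,$$
where $x\in Q$ and $z,z'\in\bigcup_{w'}\gamma_{ww'}Q$. The word $w'$ may be empty.

**Lemma 3.2.** There is $\rho<1$ such that $\sum_{|w|=n}p(w)\omega(w)\le C\rho^n$.

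*Proof.* First fix $x$. By the first variation formula, the derivative of $d(\cdot,z)-d(\cdot,z')$ along $[o,x]$ is at most $C\operatorname{wd}_0(\cdot,\gamma_wo)$ almost everywhere. At each point of $Q$, Lemma 3.1 bounds the weighted sum of these widths by $C(\delta+\delta^{-2}e^{-cn})$ for every $\delta\le1$. This gives an exponential bound for fixed $x$. The expression defining $\omega$ is $2$-Lipschitz in $x$, so summing over an $e^{-c'n}$-net of $Q$, with $c'$ small, finishes the proof. ∎

## 4. Expansion and branching of wavefronts

Identify the directions at a point of $\tilde M$ with $\mathbb R/\mathbb Z$. Write $c_\theta$ for the geodesic with direction $\theta$, $j_\theta$ for its radial field, and $\Delta_i(\theta)$ for the dyadic interval of length $2^{-i}$ containing $\theta$. A measure $m$ *$R$-branches at $(\theta,i)$* if
$$m(\Delta_{i+R}(\theta))\le\tfrac1{100}\,m(\Delta_i(\theta)).$$

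**Proposition 4.1.** For every $C_0$ there is $C_1$ with the following property. For each small $\eta>0$ there is $R$ such that the following holds for all large $n$.

Let $1\le t_0\le T-1$ and $T\le C_0n$. Let $m$ be a finitely supported measure of mass at most $1$ on directions $\theta$ for which $c_\theta|_{[0,T]}$ is minimizing. Assume:

1. $d(\dot c_\theta(t),\dot c_{\theta'}(t))\le1/n$ for $\theta,\theta'\in\operatorname{supp}m$ and $1\le t<t_0$;
2. $m\{\theta:c_\theta(t)\in U\}\le e^{\eta n-h(t-t_0)}$ for all unit balls $U$ and all $t\in[t_0,T]$.

Then, outside a set of measure $e^{-\eta n}$:

* **(a)** $j_\theta(t)\ge e^{h(t-s)-C_1\eta n}j_\theta(s)$ for $t_0\le s\le t\le T-1$;
* **(b)** $m$ $R$-branches at $(\theta,i)$ for all but $C_1\eta n$ of the integers $i\ge0$ with $1\le2^i/j_\theta(t_0)\le e^{h(T-t_0)}$.

*Proof.* Here $C$ is independent of $\eta$. Constants depending on $\eta$ are absorbed into $e^{\eta n}$. We may assume that $T-t_0$ exceeds a large multiple of $\eta n$, since otherwise the conclusions are immediate from (2.3).

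**Step 1: a tree of intervals.** Embed $SM$ in Euclidean space, with $\|D\phi_t\|\le e^{\Lambda|t|}$ for $|t|\ge1$. Choose an integer $q\ge3$ with $2\Lambda/(q-1)<\eta/2$, then a large time $\tau$, and then a small $\epsilon$. Put $P=2e^{\Lambda\tau}$, and let $\zeta_k(\theta)\in SM$ be the projection of $\dot c_\theta(k\tau)$.

The *$k$-size* of a dyadic interval $I$ is $s_k(I)=|I|\max_I|\zeta_k'|$. Call $I$ *$k$-regular* if
$$|I|^i\max_I|\zeta_k^{(i)}|\le s_k(I)/2\qquad(2\le i\le q).$$
On such an interval, the component of $\zeta_k'$ in some fixed direction is at least $\frac12\max_I|\zeta'_k|$. Its dyadic subintervals are again $k$-regular.

We build nested partitions $\mathcal P_k$ into $k$-regular intervals of $k$-size at most $\epsilon$. For $\mathcal P_0$ take a fixed fine dyadic partition. Given $I\in\mathcal P_k$ of size $s$, rescale it to $[0,1]$ and put $f=\zeta_{k+1}'/s$. In the chain rule for $\zeta_{k+1}=\phi_\tau\circ\zeta_k$, the nonlinear terms are $O_{\tau,q}(s^2)$. So for small $\epsilon$,
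$$|f|\ge P^{-1},\qquad |f^{(i)}|\le P\quad(0\le i\le q-1).$$
Every dyadic subinterval of length at most $1/(2P^2)$ is therefore $(k+1)$-regular.

We claim that $I$ has at most $C_qP^{2/(q-1)}\log P$ maximal $(k+1)$-regular subintervals. Cut $I$ into $O(P^{2/(q-1)})$ equal dyadic pieces, each of length $l$ with $Pl^{q-1}\le1/(100P)$. On one piece let $\Pi$ be the Taylor polynomial of $f$ of degree $q-2$. For subintervals $J$ of this piece,
$$|J|^i|(f-\Pi)^{(i)}|\le1/(100P)\qquad(0\le i\le q-1).$$
Suppose $J$ is at distance at least $N|J|$ from the complex zeros of the real polynomial $|\Pi|^2$. Then $|\Pi|$ varies by a factor at most $C_q$ on the concentric interval of length $N|J|$. Markov's inequality for polynomials gives $|J|^i|\Pi^{(i)}|\le C_qN^{-1}\max_J|\Pi|$ for $i\ge1$. So $J$ is regular if $N=N(q)$ is large. Each piece thus contains $O_q(1)$ irregular intervals in each of $O(\log P)$ generations, which proves the claim. For large $\tau$ the bound is at most $e^{\eta\tau}/10$.

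Cut each maximal regular $J$ into $2^a$ equal parts, with $a\ge0$ least such that $s_{k+1}(J)\le2^a\epsilon$. These parts are the *children* of $I$. They are *active* if $a\ge1$. The construction gives:

* **(T1)** $I$ has at most $e^{\eta\tau}$ inactive children. At most $e^{\eta\tau}$ children have $\zeta_{k+1}$-image meeting a given $\epsilon$-ball.
* **(T2)** Each child has length at least $|I|/(8P^3)\ge e^{-C\tau}|I|$.
* **(T3)** On $I\in\mathcal P_k$ we have $|I||\zeta'_k|\le\epsilon$. If $I$ is active, also $|I||\zeta_k'|\ge\epsilon/4$.

For the second part of (T1), each active child of $J$ advances at least $\epsilon/4$ in one fixed direction. So at most ten children of $J$ meet the ball.

Write $I_t=I_t(\theta)$ for the element of $\mathcal P_{\lfloor t/\tau\rfloor}$ containing $\theta$.

**Step 2: counting.** By Fact 3, there is a large multiple $L\ge1/\eta$ of $\tau$ such that $e^{(h+\eta)L}$ open Bowen balls of length $L$ and radius $\epsilon$ cover $\mathcal M$. By compactness, for some $L_1$ they cover every vector whose lifted geodesic minimizes on $[-L_1,L_1]$.

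Call an interval *charged* if it has positive $m$-measure. By (T1), if $t\in[L_1,T-L_1]$ is a multiple of $\tau$, then
$$\text{each }I_t\text{ has at most }e^{(h+2\eta)L}\text{ charged descendants }I_{t+L}.\tag{4.1}$$
Before time $t_0$, assumption 1 and (T1) allow only $e^{\eta\tau}$ charged children per step. Together with assumption 2 and (T3), this gives, for $s,t\in[t_0,T]$,
$$\#\{\text{charged }I_s\}\le e^{C\eta n+h(s-t_0)},\qquad m(I_t)\le e^{C\eta n-h(t-t_0)}.\tag{4.2}$$

Take $C'$ large. If we mark at most $e^{h(t-s)-C'\eta n}$ descendants $I_t$ of each $I_s$, then the marked intervals have total measure at most $e^{-2\eta n}$. Apply this, for all multiples $s<t$ of $\tau$ in $[t_0,T]$, to two families:

* the descendants of relative length at least $e^{C'\eta n-h(t-s)}$;
* when $h(t-s)\ge(C'+C_0)\eta n$, the descendants reached through inactive children only.

Outside a set of measure $Cn^2e^{-2\eta n}$, we obtain
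$$|I_t|\le e^{C\eta n-h(t-s)}|I_s|,\tag{4.3}$$
and every time interval of length $C\eta n$ in $[t_0,T]$ contains an active step. By (T2), (T3) and (2.3), the latter implies
$$|I_t|\,j_\theta(t)=e^{O(\eta n)}\qquad(t_0\le t\le T-1).\tag{4.4}$$
Now (a) follows from (4.3) and (4.4).

**Step 3: branching.** Let $s_0$ be the first multiple of $\tau$ after $t_0+L_1$. Put $s_k=s_0+kL$, and let $s_N$ be the last such time before $T-L_1$. Define
$$a_k=\log\frac{m(I_{s_k})}{m(I_{s_{k+1}})}-(h+2\eta)L\qquad(0\le k<N).$$
By (4.1), the average of $e^{a_k}$ on each charged $I_{s_k}$ is at most $1$. Hence $\int\exp(\sum a_k^+)\,dm\le2^N$. Since $N\le C_0\eta n$, we have $\sum a_k^+\le C\eta n$ outside measure $e^{-2\eta n}$.

The first bound in (4.2) gives $m(I_{s_0})\ge e^{-C\eta n}$ outside measure $e^{-2\eta n}$. The second then gives $\sum a_k\ge-C\eta n$. Therefore $\sum a_k^-\le C\eta n$. For all but $C\eta n/L$ indices $k$, it follows that
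$$m(I_{s_{k+1}})\le e^{-hL/2}m(I_{s_k})\le m(I_{s_k})/100.\tag{4.5}$$

By (T2), each block spans at most $CL$ dyadic generations. Take $R=\lceil2CL\rceil$. If (4.5) holds for $k\ge1$, then $m$ $R$-branches at every generation between those of $I_{s_{k-1}}$ and $I_{s_k}$. This leaves out at most $C\eta n$ generations between those of $I_{s_0}$ and $I_{s_N}$. By (4.3) and (4.4), this range contains all but $C\eta n$ of the generations in (b). ∎

## 5. A bilinear estimate

**Proposition 5.1.** For each $R$ there are $C,c>0$ with the following property. Let $B\ge2$ and $N=\lfloor\log_2B\rfloor$. For $l=1,2$, let $m_l$ be a probability measure on $[0,1)$. Let $G_l$ be a measurable set of points $x$ such that $m_l$ $R$-branches at $(x,i)$ for all but $N/20$ of the $i\in[0,N)$. Then, for $|f_1|,|f_2|\le1$,
$$\Big|\int_{G_1}\int_{G_2}e^{\pm iBxy}f_1(x)f_2(y)\,dm_2(y)\,dm_1(x)\Big|\le CB^{-c}.$$

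*Proof.* Let $(m,G)$ be either pair. We first show that, for some $k=k(R)$,
$$m^{\otimes2k}\big\{x\in G^{2k}:|x_1+\dots+x_k-x_{k+1}-\dots-x_{2k}|\le2^{-N}\big\}\le C2^{-3N/4}.\tag{5.1}$$

Take a large integer $L>R$, and put $k=4^L$. Let the $x_a$ be independent with law $m$. Let $\mathcal F_i$ be generated by the intervals $\Delta_i(x_a)$, and put
$$Z_i=2^ik^{-1/2}\,\mathbb E\Big[\sum_a\pm x_a\,\Big|\,\mathcal F_i\Big],$$
with the signs of (5.1). Then $Z_{i+L}=2^L(Z_i+\xi)$, where $\xi=k^{-1/2}\sum\xi_a$. Given $\mathcal F_i$, the $\xi_a$ are independent, centred and bounded by $1$. Hoeffding's inequality bounds the conditional mean of $e^{10|\xi|}$ by an absolute constant, so
$$\mathbb E[e^{-|Z_{i+L}|}\mid\mathcal F_i]\le Ce^{-10|Z_i|}.\tag{5.2}$$

Let $E_i\in\mathcal F_{i+L}$ be the event that $m$ $R$-branches at $(x_a,i)$ for at least $k$ indices $a$. We claim that
$$\mathbb E[e^{-|Z_{i+L}|}1_{E_i}\mid\mathcal F_i]\le C_R2^{-L}.\tag{5.3}$$
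Call $\Delta$ *concentrated* if a subinterval of length $2^{-R}|\Delta|$ carries $99\%$ of its mass. Given a concentrated interval, branching has probability at most $3/100$. There are two cases.

* At least $3k/2$ of the $\Delta_i(x_a)$ are concentrated. Then $E_i$ requires at least $k/2$ branchings among them. By Chebyshev's inequality this has conditional probability $O(1/k)$.
* At least $k/2$ are not concentrated. For those, $\xi_a$ has variance at least $4^{-R-1}/100-4^{-L}\ge c_R$. By the Berry–Esseen theorem, $\xi$ falls in any interval of length $2^{-L}$ with probability at most $C_R(2^{-L}+k^{-1/2})$.

Either case gives (5.3). The geometric mean of (5.2) and (5.3), with weights $0.1$ and $0.9$, together with (5.2) off $E_i$, gives
$$\mathbb E\big[e^{-|Z_{i+L}|}\,2^{0.9L1_{E_i}}\mid\mathcal F_i\big]\le C_Re^{-|Z_i|}.\tag{5.4}$$

On $G^{2k}$, the event $E_i$ holds for at least $0.9N$ of the $i\in[0,N)$. So it holds at least $0.9N/L$ times in some residue class modulo $L$. Iterate (5.4) along each residue class up to its first index $i_*\ge N$. On the event in (5.1), $Z_{i_*}=O_L(1)$. Its probability is thus at most $C_LC_R^{N/L+1}2^{-0.81N}$. For $L$ large this proves (5.1).

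Let $I$ be the integral to be estimated. Hölder's inequality, once in each variable, gives
$$|I|^{k^2}\le\Big|\iint e^{\pm iBxy}\,d\lambda_1(x)\,d\lambda_2(y)\Big|$$
for complex measures on $[0,k]$ with $|\lambda_l|\le(m_l|_{G_l})^{*k}$. The double large sieve [BI] bounds the square of the right side by
$$C_kB\prod_{l=1,2}(|\lambda_l|\otimes|\lambda_l|)\{|x-x'|\le1/B\}.$$
By (5.1), this is at most $CB^{-1/2}$. ∎

## 6. Cancellation in sums over words

### Linearization near a segment

Let $c:[0,T]\to\tilde M$ be a segment with radial field $j$. Suppose that, for some large $H$,
$$T\le H,\qquad j(t)^2\int_t^{T-1}j^{-2}\le H\quad(0<t\le T-1).\tag{6.1}$$
Fix $0\le t_1<t_2\le T-1$. Let $J$ solve $J''+KJ=0$ with $J(t_1)=0$, $J'(t_1)=1$. The ratio $J/j$ is nondecreasing, so (6.1) also holds for $J$ on $(t_1,T-1]$.

**Lemma 6.1.** Suppose $y''+(K+q)y=0$ on $[t_1,t_2]$, $y(t_1)=0$, and $|q|\le\delta\le1/(2H^2)$. Then $y=y'(t_1)J\,(1+O(H^2\delta))$.

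*Proof.* The ratio $z=y/J$ satisfies $(J^2z')'=-qJ^2z$. Its total variation is therefore at most
$$\sup|z|\int_{t_1}^{t_2}|q(t)|J(t)^2\int_t^{t_2}J^{-2}\,dt\le H^2\delta\sup|z|.\qquad∎$$

In Fermi coordinates $(t,y)$ along $c$, the metric is $E^2dt^2+dy^2$ with $E=1-Ky^2/2+O(y^3)$. These coordinates are valid on a strip of uniform width. Geodesic graphs satisfy
$$y''=EE_y+(E_t/E)y'+2(E_y/E)y'^2.$$
For graphs that are $C^1$-small, this has the form
$$y''+(K+q)y=0,\qquad |q|\le C(|y|+|y'|).\tag{6.2}$$

**Lemma 6.2.** Let $1\le t_1$, $t_1+1\le t_2\le T-2$ and $\delta\le H^{-10}$. There is a smooth function $S$ on $[-\delta,\delta]^2$ such that:

* $S(x,y)$ is the length of a curve from $(t_1,x)$ to $(t_2,y)$;
* every geodesic graph over $[t_1,t_2]$ with $C^1$ norm at most $\delta$ and end values $x,y$ has length $S(x,y)$;
* $\partial_x\partial_yS=-(1+O(\delta^{1/2}))/J(t_2)$.

*Proof.* The Dirichlet Green kernel of $-\partial_t^2-K$ is $J(t)J(t')\int_{\max(t,t')}^{t_2}J^{-2}$. It is bounded by the geometric mean of its two diagonal values, hence by $H$. So the linear boundary value problem has a solution operator of norm $O(H^2)$ from $C^0\times\mathbb R^2$ to $C^1$.

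The nonlinearity is quadratic. The contraction principle gives a unique geodesic graph of $C^1$ norm $O(H^2\delta)$ with end values $x,y$, depending smoothly on them. Let $S$ be its length.

The first variation formula gives $\partial_x\partial_yS=-\cos\vartheta_1\cos\vartheta_2/\tilde J$. Here $\vartheta_1,\vartheta_2=O(H^2\delta)$ are the angles of the graph with $\partial_t$ at its ends, and $\tilde J$ is the final value of its radial field. Arclength on the graph differs from $t-t_1$ by $O(H^5\delta^2)$, and its curvature function differs from $K$ by $O(H^2\delta)$. Lemma 6.1 and (2.3) give $\tilde J=J(t_2)(1+O(H^4\delta))$. ∎

### The main estimate

Put $\Phi(u,v)=\ell(uv)-\ell(u)-\ell(v)$. This function is bounded.

**Proposition 6.3.** For every sufficiently large $A$ there is $c>0$ with the following property. Let $|\operatorname{Re}s-h|\le1$, let $b=\operatorname{Im}s$ have large absolute value, and put $n=\lceil A\log|b|\rceil$. Then, for $|f_1|,|f_2|\le1$,
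$$\Big|\sum_{\substack{|u|=|v|=n\\ uv\text{ a word}}}p(u)p(v)f_1(u)f_2(v)e^{-s\Phi(u,v)}\Big|\le e^{-cn}.$$

*Proof.* Fix the middle vertex. By (2.1), we may treat $u,v$ as independent random words with probabilities proportional to their weights. Translate $c_{uv}$ so that it runs from $\gamma_u^{-1}o$ to $\gamma_vo$.

Put $\alpha=1/A$, and choose successively
$$\alpha\gg\alpha_1\gg\alpha_2\gg\eta>0.$$
Constants $C$ are independent of these parameters, while $c$ may depend on them. We take $n$ large.

**Step 1: good pairs.** Apply Proposition 4.1(a), with $t_0=1$, to the words $uv$ with a given value of $\lfloor\ell(uv)\rfloor$, viewed from their initial point. Assumption 2 follows from (2.2). Except with probability $Cne^{-\eta n}$, the radial field of $c_{uv}$ satisfies
$$j(t')\ge e^{h(t'-t)-C\eta n}j(t)\qquad(1\le t\le t'\le\ell(uv)-1).\tag{6.3}$$
This implies (6.1) with $H=e^{C\eta n}$. Define $d_*=O(\eta n)$ by $e^{\eta n-hd_*/2}=H^{-3}$.

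For $|w|\le n/2$, let $m_{u,w}$ be the law of the initial direction of $c_{uv}$, given $u$ and given that $v$ begins with $w$. If $uw$ is thin, Proposition 4.1 applies to $m_{u,w}$ with
$$t_0=\ell(uw)-d_*,\qquad T=\ell(uw)+n/C,$$
and with $\eta$ replaced by $C\eta$. Assumption 1 follows from (3.1), and assumption 2 from (2.2).

Call $(u,v)$ *good* if the following conditions hold, together with their analogues for the reversed word and reversed segment:

* $uv$ is thin and (6.3) holds.
* For every prefix $w$ of $v$ with $0\le|w|\le n/2$, the measure $m_{u,w}$ $R$-branches at the initial direction of $c_{uv}$ for all but $C\eta n$ of the $i$ with $1\le2^i/j(\ell(uw)-d_*)\le e^{n/C}$.

A pair is good with probability at least $1-e^{-\eta n/2}$.

**Step 2: a reference segment.** Call $w$ *usable* if, for all $|f_1|,|f_2|\le1$,
$$\big|\mathbb E[f_1(u)f_2(v)e^{-s\Phi(u,v)}\mid v\text{ begins with }w]\big|\le e^{-cn}.$$
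By partitioning according to the shortest usable prefix, it suffices to show that $v$ has a usable prefix except with exponentially small probability.

By Markov's inequality, with probability at least $1-e^{-\eta n/8}$ a pair $(u_0,v_0)$ is good and satisfies, for every prefix $w$ of $v_0$,
$$\mathbb P\big((u,v_0)\text{ is not good}\big)\le e^{-\eta n/4},\quad
\mathbb P\big((u_0,v)\text{ is not good}\mid v\text{ begins with }w\big)\le e^{-\eta n/4}.\tag{6.4}$$
Fix such a pair. We will find a usable prefix of $v_0$.

Use Fermi coordinates along $c_{00}=c_{u_0v_0}$. Let $T$ be its length, $j$ its radial field, and $j^-$ the radial field from its endpoint, written in the same parameter $t$. For a prefix $w$ of $v_0$, put
$$T_1=T-\ell(v_0),\qquad T_2=\ell(u_0w),\qquad t_1=T_1+\alpha_1n,\qquad t_2=T_2-\alpha_1n.$$
Thus $c_{00}$ is near $o$ at time $T_1$ and near $\gamma_wo$ at time $T_2$. When $t_2\ge t_1+1$, put
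$$\lambda_1=j^-(T_1+d_*),\quad\lambda_2=j(T_2-d_*),\quad\kappa=\frac1{J(t_2)},\quad B=|b|\kappa\,\frac{j^-(t_1)}{\lambda_1}\,\frac{j(t_2)}{\lambda_2}.$$
The last two factors are $e^{O(\alpha_1n)}$. By (2.3), (6.3) and the monotonicity of $J/j$,
$$e^{h(t_2-t_1)-C\eta n}\le\kappa^{-1}\le Ce^{\Lambda(t_2-t_1)}.$$

So $B\ge e^{\alpha n/2}$ when $t_2-t_1$ is bounded. Since $A$ is large, $B<1$ when $|w|=\lfloor n/2\rfloor$. Adding one letter changes $B$ by a bounded factor. We can therefore choose $w$ with
$$B\asymp e^{\alpha_2n},\qquad |b|\kappa\le e^{C\alpha_1n},\qquad t_2-t_1\ge\alpha n/C.\tag{6.5}$$

**Step 3: the cross-ratio is bilinear.** Let $v$ begin with $w$, and suppose that $(u,v_0)$ and $(u_0,v)$ are good. Write $c_{10}=c_{uv_0}$, $c_{01}=c_{u_0v}$ and $c_{11}=c_{uv}$. Let $\ell_{kl}$ be the length of $c_{kl}$.

The segments in each of the pairs $(c_{00},c_{01})$ and $(c_{10},c_{11})$ share their initial point and pass near $\gamma_wo$. Those in each of $(c_{00},c_{10})$ and $(c_{01},c_{11})$ share their endpoint and pass near $o$. Thinness applies to all four pairs.

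It follows that each $c_{kl}$ contains a graph over $[t_1,t_2]$ of $C^1$ norm at most $\delta=e^{-h\alpha_1n/4}$. Let $x_{kl},y_{kl}$ be its end values, so $x_{00}=y_{00}=0$. Thinness and (6.5) also give
$$|x_{01}|+|x_{11}-x_{10}|+|y_{10}|+|y_{11}-y_{01}|\le e^{-\alpha n/C}.\tag{6.6}$$

Put $\Xi=\ell_{11}+\ell_{00}-\ell_{10}-\ell_{01}$. Cut $c_{10}$ and $c_{01}$ at the transversals $t=t_1,t_2$. Reconnect their outer pieces by curves from Lemma 6.2, to obtain competitors for $c_{11}$ and $c_{00}$. Minimality gives
$$\Xi\le S(x_{10},y_{01})+S(x_{01},y_{10})-S(x_{10},y_{10})-S(x_{01},y_{01}).$$
Cutting and reconnecting $c_{11}$ and $c_{00}$ instead gives
$$\Xi\ge S(x_{11},y_{11})+S(0,0)-S(x_{11},0)-S(0,y_{11}).$$
Both bounds are integrals of $\partial_x\partial_yS$ over rectangles. By Lemma 6.2 and (6.6),
$$\Xi=-\kappa x_{10}y_{01}(1+O(\delta^{1/2}))+O(\kappa e^{-\alpha n/C}).$$

Let $Y(v)$ be the signed angle between $c_{00}$ and $c_{01}$ at their initial point. Let $X(u)$ be the signed angle between $c_{00}$ and $c_{10}$ at their endpoint.

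On $[0,T_2-d_*]$, the segments $c_{00}$ and $c_{01}$ are $O(H^{-3})$-close. Lemma 6.1 and (6.2) give $|\lambda_2Y|\le1$. Lemma 6.1 also shows that the radial field of $c_{01}$ at time $T_2-d_*$ is $\asymp\lambda_2$. On $[0,t_2]$ it gives the sharper relation
$$y_{01}=Yj(t_2)(1+O(\delta^{1/2})).$$
The symmetric statements hold for $X$. Since $\alpha_2\ll\alpha_1\ll\alpha$, (6.5) yields
$$b\,\Xi=\pm B(\lambda_1X)(\lambda_2Y)+O(e^{-cn}),$$
with a fixed sign. In particular $\Xi=O(e^{-cn})$.

Now $\Phi(u,v)=\Phi(u,v_0)+\Phi(u_0,v)-\Phi(u_0,v_0)+\Xi$. Hence
$$e^{-s\Phi(u,v)}=g_1(u)g_2(v)\,e^{\mp iB(\lambda_1X)(\lambda_2Y)}+O(e^{-cn}),\qquad |g_1|,|g_2|\le C.\tag{6.7}$$

**Step 4: conclusion.** The law of the initial direction of $c_{01}$ is $m_{u_0,w}$. The law of the terminal direction of $c_{10}$ is its reversed analogue, with empty prefix. By (6.3), $\lambda_1,\lambda_2\ge1$. The directions that occur lie in boundedly many dyadic intervals, of lengths $\asymp\lambda_2^{-1}$ and $\asymp\lambda_1^{-1}$ respectively.

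Restrict to one interval on each side, normalize the measures, and rescale to $[0,1)$. The phase in (6.7) becomes $\pm B'xy$ plus functions of one variable, with $B'\asymp e^{\alpha_2n}$. By Steps 1 and 3, directions coming from good pairs branch at all but $C\eta n$ of the first $\log_2B'$ generations. Since $\eta\ll\alpha_2$, they satisfy the hypothesis of Proposition 5.1.

Apply that proposition to the conditional expectations, given the direction, of $f_1g_11_{\{(u,v_0)\text{ good}\}}$ and $f_2g_21_{\{(u_0,v)\text{ good}\}}$. The result is $O(e^{-cn})$. The remaining pairs are controlled by (6.4). Thus $w$ is usable. ∎

## 7. A renewal theorem

Let $\Sigma$ be the space of one-sided infinite paths, with shift $\sigma$ and cylinders $[w]$. Using a Banach limit, define
$$r(x)=\operatorname{LIM}_k\big(\ell(x_0\dots x_k)-\ell(x_1\dots x_k)\big),\qquad r_n=\sum_{i<n}r\circ\sigma^i.$$
For $x\in[w]$ with $|w|=n$,
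$$r_n(x)=\ell(w)+O(1),\qquad |r(x)-\ell(w)+\ell(\sigma w)|\le\omega(w).\tag{7.1}$$

Put $L_sf(x)=\sum_{\sigma y=x}e^{-sr(y)}f(y)$. The Schauder–Tychonoff theorem gives a positive normalized eigenfunctional of $L_h$ on bounded functions. By (2.1) and (7.1), its eigenvalue is $1$. Its values on cylinders define a probability measure $\nu$ with $\nu[w]\asymp p(w)$.

With $\rho$ as in Lemma 3.2, define
$$V_n(f)=\sum_{|w|=n}\nu[w]\operatorname{osc}_{[w]}f,\qquad
\|f\|_b=\sup|f|+\frac{\sup_{n\ge1}\rho^{-n}V_n(f)}{1+|b|}.$$
Let $\mathcal B$ be the Banach algebra with norm $\|\cdot\|=\|\cdot\|_0$. By Lemma 3.2, $r\in\mathcal B$. Real functions in $\mathcal B$ are squeezed between locally constant functions with arbitrarily close integrals. So they are $\nu$-measurable, and the eigenfunctional agrees with $\nu$ on them. In particular $L_h$ preserves $\nu$-integrals. Write $|f|_1$ for the $L^1(\nu)$ norm.

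**Proposition 7.1.** There are $\varepsilon>0$ and $\psi\in\mathcal B$, with $\psi\asymp1$, such that $\mu=\psi\nu$ is a $\sigma$-invariant probability measure, $\bar r=\int r\,d\mu>0$, and
$$N_f(T,x):=\sum_{n\ge0}\ \sum_{\sigma^ny=x}f(y)1_{\{r_n(y)\le T\}}
=\frac{\psi(x)\nu(f)}{h\bar r}e^{hT}+O(\|f\|e^{(h-\varepsilon)T}),$$
uniformly in $x\in\Sigma$, $f\in\mathcal B$ and $T\in\mathbb R$.

*Proof.* Let $s=h+a+ib$ with $|a|\le1$. Summing over inverse branches gives
$$\sup|L_s^nf|\le Ce^{C|a|n}\big(|f|_1+V_n(f)\big),$$
$$V_k(L_s^nf)\le Ce^{C|a|n}\big(V_{n+k}(f)+|s|\rho^k\sup|f|\big).$$
The second inequality uses $V_{n+k}(r_n)\le C\sum_{i<n}V_{n+k-i}(r)\le C\rho^k$. Together they give $\|L_s^n\|_b\le Ce^{C|a|n}$ and
$$\|L_s^{2n}f\|_b\le Ce^{C|a|n}\big(|f|_1+(1+|b|)\rho^n\|f\|_b\big).\tag{7.2}$$

*Large $|b|$.* Take $n=\lceil A\log|b|\rceil$, with $A$ so large that Proposition 6.3 applies and $|b|\rho^n\le\rho^{n/2}$. For $x\in[v]$ with $|v|=n$, write $L_s^nf(x)=\sum_ue^{-sr_n(ux)}f(ux)$. Replace $r_n(ux)$ by $\ell(uv)-\ell(v)$. By (7.1) and Lemma 3.2, the mean error of this replacement is $O(\rho^n)$. Also replace $f(ux)$ by one value of $f$ on $[u]$. Proposition 6.3 then gives
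$$|L_s^nf|_1\le Ce^{C|a|n}(e^{-cn}+|b|\rho^n)\|f\|_b.$$
With (7.2), this gives $\|L_s^{3n}\|_b\le1/2$ for $|a|$ small and $|b|$ large. In that region,
$$\|(1-L_s)^{-1}\|\le|b|^C.\tag{7.3}$$

*Bounded $|b|$.* Let $a=0$. Apply (7.2) to $f$ minus its values at chosen points of the $n$-cylinders. This shows that $L_s^{2n}$ is within $O_b(\rho^n)$ of an operator of finite rank. So $L_s$ has essential spectral radius less than $1$.

Suppose $L_sf=f\ne0$. Then $|f|_1>0$ by (7.2). Also $|f|\le L_h|f|$, with equality almost everywhere because the integrals agree. By aperiodicity there is $n_0$ such that every nonnegative $g\in\mathcal B$ satisfies
$$L_h^{n+n_0}g\ge c\,(|g|_1-V_n(g)).\tag{7.4}$$
Hence $|f|>0$ almost everywhere. Equality in the triangle inequality shows that $\chi=f/|f|$ satisfies $\chi\circ\sigma=e^{-ibr}\chi$ almost everywhere. So $|f|\chi^k$ is fixed by $L_{h+ikb}$ in $L^1$.

If $b\ne0$ and $k$ is large, the powers of $L_{h+ikb}$ tend to zero on $\mathcal B$. They are $L^1$ contractions and $\mathcal B$ is dense, so they tend to zero strongly on $L^1$. This is a contradiction. Thus $1-L_{h+ib}$ is invertible for $b\ne0$.

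At $s=h$, the eigenvalue $1$ is semisimple because the powers are bounded. The Cesàro averages of $L_h^n1\asymp1$ converge to a fixed function $\psi$ with $\nu(\psi)=1$. If $f$ is real and fixed, then $f^+$ and $f^-$ are fixed almost everywhere, and by (7.4) one of them vanishes almost everywhere. So the eigenvalue is simple. Its derivative in $s$ is $-\bar r$, and $\bar r>0$ by (7.1).

By compactness, $(1-L_s)^{-1}$ is therefore meromorphic on $\operatorname{Re}s>h-2\varepsilon_0$ for some $\varepsilon_0\in(0,h/2)$, and (7.3) holds for $|\operatorname{Re}s-h|\le\varepsilon_0$. Its only pole is simple, at $h$, with residue $\psi\otimes\nu/\bar r$.

*Inversion.* We may assume $f\ge0$. Then $N_f(\cdot,x)$ is nondecreasing, with Laplace–Stieltjes transform $(1-L_s)^{-1}f(x)$. Convolve it with a smooth bump of width $\delta$ and move the inversion contour to $\operatorname{Re}s=h-\varepsilon_0$. By (7.3) and monotonicity, $N_f$ equals the stated main term up to
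$$O\big(\|f\|(\delta e^{hT}+\delta^{-C}e^{(h-\varepsilon_0)T})\big).$$
For $T\ge0$ take $\delta=e^{-\varepsilon T}$ with $\varepsilon$ small. For $T<0$ the assertion is immediate. ∎

## 8. Proofs of the theorems

Choose a point $x_w$ in each cylinder $[w]$. Below, $m=\lfloor\delta T\rfloor$ for a small fixed $\delta>0$. There are at most $e^{Cm}$ cylinders of length $m$, and their indicators have norm at most $e^{Cm}$.

### Closed geodesics

For nonnegative $f\in\mathcal B$, put
$$\Theta_f(T)=\sum_{n\ge1}\sum_{\sigma^ny=y}f(y)1_{\{r_n(y)\le T\}}.$$
Only $n\le CT$ contribute, and the terms with $n<m$ total $O(e^{Cm})$.

For $n\ge m$, send $y=W^\infty$, where $|W|=n$, to $y'=Wx_w$, where $w$ is the prefix of $W$ of length $m$. This is a bijection onto $\bigcup_{|w|=m}[w]\cap\sigma^{-n}x_w$. The points $y,y'$ share $n+m$ letters. The weights $e^{-hr_n(y)}\asymp p(W)$ are invariant under cyclic shifts, so
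$$\sum_{\sigma^ny=y}e^{-hr_n(y)}\big(|r_n(y)-r_n(y')|+|f(y)-f(y')|\big)\le C_fn\rho^m.$$
Among points with $r_n(y)\le T+C$, the discrepancy thus exceeds $\rho^{m/2}$ for only $O(T^2\rho^{m/2}e^{hT})$ of them.

Up to these errors, $\Theta_f(T)$ lies between the two sums $\sum_wN_{f1_{[w]}}(T\pm\rho^{m/2},x_w)$. Also
$$\sum_{|w|=m}\psi(x_w)\nu(f1_{[w]})=\mu(f)+O(\rho^m).$$
For small $\delta$, and a smaller $\varepsilon$, Proposition 7.1 gives
$$\Theta_f(T)=\frac{\mu(f)}{h\bar r}e^{hT}+O(e^{(h-\varepsilon)T}).$$

By linearity this holds for $f=r$. By (7.1) and Fact 4, the sum of $r$ over a cycle is the length of the corresponding free homotopy class. Fact 5 therefore gives
$$\sum_{[\gamma]\text{ primitive}}\ \sum_{k\ge1:\ k\,\mathrm{length}[\gamma]\le T}\mathrm{length}[\gamma]=\frac{e^{hT}}h+O(e^{(h-\varepsilon)T}).$$
The terms with $k\ge2$ contribute $O(Te^{hT/2})$. Partial summation gives the formula for $\pi(T)$.

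### Orbits and volume

By Fact 5, it suffices to count words $W$ with prescribed end vertices and $d(x,\gamma_Wy)\le T$, for $x,y\in Q$. Words shorter than $2m$ contribute $O(e^{Cm})$. For the others, let $w,w'$ be the prefix and suffix of length $m$, and write $W=W_0w'$.

Apply Lemma 3.2 at both ends of $W$, and sum (7.1) along $W_0$. This gives
$$d(x,\gamma_Wy)=r_{|W_0|}(W_0x_{w'})+F_{x,y}(w,w')+e(W).$$
Here $F_{x,y}(w,w')=\ell(w')+O(1)$, and $\sum_{|W|=n}p(W)|e(W)|\le C\rho^m$ for every $n$.

Discard the words with $|e(W)|>\rho^{m/2}$. Apply Proposition 7.1 to $N_{1_{[w]}}(T-F_{x,y}(w,w')\pm\rho^{m/2},x_{w'})$ and sum over $w,w'$. The count is
$$c_m(x,y)e^{hT}+O\big(T\rho^{m/2}e^{hT}+e^{Cm+(h-\varepsilon)T}\big),$$
where $c_m(x,y)\asymp1$ depends on $m$ but not otherwise on $T$.

The same estimate holds with $m+1$ in place of $m$. Comparing the two shows that $c_m$ converges uniformly at an exponential rate. This proves the orbit count. Integrating in $y$ over a fundamental domain gives the volume formula, and completes the proof of Theorem A. ∎

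### Exponential mixing

**The measure.** Extend $\mu$ to two-sided paths. Put $z_l=\gamma_{x_0\dots x_{l-1}}o$ and $z_{-k}=\gamma_{x_{-k}\dots x_{-1}}^{-1}o$. Parametrize the chosen segment from $z_{-k}$ to $z_l$ so that it ends at time $d(o,z_l)$. For large $k,l$, let $v_{k,l}(x)$ be its velocity at time $0$. It is based within a bounded distance of $o$.

For $k,l=n+O(1)$, increasing either index by one changes $v_{k,l}$ by $O(e^{-cn})$ in mean. Indeed, the two segments share an endpoint, so Lemma 3.1 controls their distance near $o$. Lemma 3.2, with a larger ball $Q$ if needed, controls the change of time origin.

Thus $v_{n,n}$ converges almost surely, and exponentially in mean, to a vector $v(x)$ tangent to a minimizing line. Let $\Pi(x,t)\in\mathcal M$ be the projection of $\phi_tv(x)$. Since $d(o,z_l)-d(z_1,z_l)\to r(x)$ almost surely, $\Pi$ is invariant under
$$\mathcal S(x,t)=(\sigma x,\,t-r(x)).$$

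For large $k$ we have $r_k/k\ge c>0$, and $r_k/k=r+u\circ\sigma-u$ with $u\in\mathcal B$. So
$$\mathcal D=\{(x,t):u(x)\le t<r(x)+u(\sigma x)\}$$
is a fundamental domain for $\mathcal S$, of $\mu\times dt$ measure $\bar r$. Define
$$\mathfrak m=\bar r^{-1}\Pi_*\big((\mu\times dt)|_{\mathcal D}\big).$$
This is a flow-invariant probability measure on $\mathcal M$.

If $(x,t)\in\mathcal D$ maps into a given small Bowen ball of length $T$, then $x$ begins with one of boundedly many words $w$ with $\ell(w)=T+O(1)$. The ball therefore has measure $O(e^{-hT})$. By the Brin–Katok formula [BK], $\mathfrak m$ has entropy at least $h$, and Fact 3 gives equality. Without conjugate points $\mathcal M=SM$, and the measure of maximal entropy is unique by [CKW1].

**Correlations.** By approximation, it suffices to treat $F,G$ of Lipschitz norm at most $1$. Put $\hat F=1_{\mathcal D}\,F\circ\Pi$, and define $\hat G$ likewise. Then $\bar r\int F\cdot G\circ\phi_T\,d\mathfrak m$ equals
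$$\sum_{n\in\mathbb Z}\iint\hat F(x,t)\,\hat G\big(\mathcal S^n(x,t+T)\big)\,dt\,d\mu(x).\tag{8.1}$$
This is unchanged if both functions are composed with $\mathcal S^m$.

In $\hat F\circ\mathcal S^m$ and $\hat G\circ\mathcal S^m$, replace $v$ by $v_{m,m}$. Also replace $r_m$ and the boundaries of $\mathcal D$ by locally constant approximations. We obtain bounded functions $F_m,G_m$ of $(x_0,\dots,x_{2m-1},t)$, with $L^1$ errors $O(e^{-cm})$. They have uniformly bounded variation in $t$ and are supported where $|t-r_m(x)|\le C$.

Each $\mathcal S$-orbit meets these supports boundedly often, so the replacement changes (8.1) by $O(e^{-cm})$. For small $\delta$ and large $T$, only $n\ge0$ contribute. Since $L_h$ preserves $\nu$-integrals, the resulting expression is
$$\int d\nu(x)\int dt\int e^{-ht'}G_m(x,t+T-t')\,d_{t'}N_{\psi F_m(\cdot,t)}(t',x).$$
We have $\|\psi F_m(\cdot,t)\|\le e^{Cm}$. Proposition 7.1 and integration by parts in $t'$ turn this into
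$$\frac1{\bar r}\iint F_m\,dt\,d\mu\iint G_m\,dt\,d\mu+O(e^{Cm-\varepsilon T}).$$
The two double integrals equal $\bar r\int F\,d\mathfrak m$ and $\bar r\int G\,d\mathfrak m$ up to $O(e^{-cm})$. Dividing by $\bar r$ and taking $\delta$ small proves Theorem B. ∎
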